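\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\OS}{\operatorname{OS}}
\newcommand{\rOS}{\overline{\operatorname{OS}}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ch}{\operatorname{ch}}
\numberwithin{equation}{section}

\begin{document}

\title[On the rank of the Shapovalov form]{On the Rank of the Shapovalov Form\\ of Contragredient Lie Superalgebras}
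\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the character of an irreducible highest weight module $L(\lambda)$ over a symmetrizable contragredient Lie algebra or superalgebra depends only on which of the Casimir equations $(\gamma,\gamma)=2(\rho,\gamma)$ and $(\gamma,\gamma)=2(\lambda+\rho,\gamma)$ are satisfied. The Cartan matrix and the weight are arbitrary, and both may vary. In particular, the loci on which weight multiplicities or root multiplicities jump are unions of explicit rational linear subspaces. We deduce this from a theorem valid for every matroid: the rank of the Schechtman--Varchenko contravariant form depends only on which connected flats have weight zero.
\end{abstract}

\section{Introduction}

Let $\fg(A)$ denote the contragredient Lie algebra, or superalgebra, attached to a complex symmetric matrix $A=(a_{ij})_{i,j\in I}$, and let $L(\lambda)$ be its irreducible module of highest weight $\lambda$. After rescaling the generators, these algebras include all symmetrizable Kac--Moody algebras and superalgebras. For $\gamma=\sum c_i\alpha_i$ in the positive cone $Q^+$ of the root lattice, set
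\[
q(\gamma)=\tfrac12\Bigl(\sum_{i,j}a_{ij}c_ic_j-\sum_i a_{ii}c_i\Bigr),
\qquad
q_\lambda(\gamma)=q(\gamma)-\sum_i c_i\lambda_i ,
\]
where $\lambda_i$ is the value of $\lambda$ on the $i$-th coroot. In the usual notation, $2q(\gamma)=(\gamma,\gamma)-2(\rho,\gamma)$ and $2q_\lambda(\gamma)=(\gamma,\gamma)-2(\lambda+\rho,\gamma)$. For fixed $\gamma$, both are linear functions of the pair $(A,\lambda)$.

The multiplicity $\dim L(\lambda)_{\lambda-\beta}$ is the rank of the Shapovalov form in weight $\lambda-\beta$. Kac and Kazhdan \cite{KK} computed the determinant of this form on the Verma module (see \cite{GK07} for superalgebras). As a function of $\lambda$, it is a product of factors $q_\lambda(\gamma)$. This decides whether the form is degenerate, but it says little about the rank. A matrix of polynomials whose determinant splits into linear factors can drop rank along a nonlinear subvariety of one of the resulting hyperplanes. The problem we consider is to find the loci on which the rank drops.

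A great deal is known when the multiplicities are governed by a Weyl group. This is so for semisimple Lie algebras \cite{Soe}, for affine Lie algebras away from the critical level \cite{KT}, and for noncritical blocks of Kac--Moody algebras which contain a dominant or an antidominant weight \cite{Fie}. For the critical level of affine Lie algebras see \cite{AF}, and for superalgebras see \cite{CLW,GK15}. These methods are tied to particular classes of algebras and weights. To our knowledge, the loci in question have not been determined for arbitrary weights of indefinite Kac--Moody algebras or of affine superalgebras, nor for matrices $A$ which do not satisfy an integrality condition.

The main purpose of this paper is to show that, in all cases, the rank can change only when one of the functions above starts or ceases to vanish.

\begin{theorem}\label{t.main}
Fix the index set $I$, the parities of the generators, and $\beta\in Q^+$. Let $(A,\lambda)$ and $(A',\lambda')$ be two pairs consisting of a symmetric matrix and a weight, and let $q',q'_{\lambda'}$ be the functions attached to the second pair. Suppose that, for all $0<\gamma\le\beta$,
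\[
q(\gamma)=0\iff q'(\gamma)=0
\qquad\text{and}\qquad
q_\lambda(\gamma)=0\iff q'_{\lambda'}(\gamma)=0 .
\]
Then $\dim L(\lambda)_{\lambda-\beta}=\dim L(\lambda')_{\lambda'-\beta}$.
\end{theorem}

The same conclusion follows for the root multiplicities of $\fg(A)$ and for the composition multiplicities of Verma modules (Corollary \ref{c.mult}). For real $A$ and $\lambda$, the signature of the Shapovalov form depends only on the signs of $q$ and $q_\lambda$ (Corollary \ref{c.signature}). We do not obtain a closed character formula of Kazhdan--Lusztig type.

Schechtman and Varchenko \cite{SV} recognized the Shapovalov form as a special case of a \emph{contravariant form} $S_u$, defined for any hyperplane arrangement with weights $u$. Brylawski and Varchenko \cite{BV} extended the determinant formula for $S_u$ to matroids. The determinant is a product of the weights $u(F)$ of connected flats $F$. Problems about the degenerations of the companion form on chambers are collected in \cite{DH}. We derive Theorem \ref{t.main} from the following result, in which the matroid need not be realizable.

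\begin{theorem}\label{t.matroid}
Let $\sM$ be a simple matroid on $E$, and let $\Gamma$ be a group of automorphisms of $\sM$. Let $u,u'\in\bc^E$ be $\Gamma$-invariant, and suppose that
\[
u(F)=0\iff u'(F)=0\qquad\text{for every connected flat $F$.}
\]
Then the images of $S_u$ and $S_{u'}$ are isomorphic $\Gamma$-modules. In particular, $S_u$ and $S_{u'}$ have the same rank.
\end{theorem}

The closest precedents come from cohomology jump loci. For complex varieties, the linearity of such loci goes back to Green--Lazarsfeld \cite{GL} and Simpson \cite{Sim}; a very general form is in \cite{BW}. For complex arrangements, $S_u$ is related to the map from compactly supported to ordinary twisted cohomology \cite{SV,BBM}. A description by flats of weight zero was found for the first cohomology of Orlik--Solomon algebras by Libgober and Yuzvinsky \cite{LY}.

Our proof takes place in a finite-dimensional complex built from Chow rings of matroids. We show that this complex satisfies K\"ahler identities twisted by the weights. We then move the weights along a curve $u+\zeta v-\zeta^2\bar u$ without changing the cohomology. The model for this step is the twistor line of Hodge theory \cite{Sim}, combined with the argument of \cite{DGMS}. K\"ahler identities for complexes made of Gysin and restriction maps appear in \cite{GN}, and in tropical settings in \cite{AP1,Wang}.

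The paper is arranged as follows. Section \ref{s.prelim} recalls the Gysin model of a matroid and states the two known theorems about it that we use. Section \ref{s.form} identifies $S_u$ with a map on the cohomology of this model (cf.\ Proposition \ref{p.form}). Section \ref{s.kahler} proves the K\"ahler identities. Section \ref{s.rank} contains the proof of Theorem \ref{t.matroid}, and Section \ref{s.characters} that of Theorem \ref{t.main} and its corollaries.

\subsection{Definitions and notation}
All vector spaces are over $\bc$. We write $\{X,Y\}=XY+YX$.

Let $\sM$ be a simple matroid of rank $r\ge1$ on $E$. Let $\cC(\sM)$ be the set of its nonempty connected flats, singletons included. A subset $\sigma\subset\cC(\sM)$ is \emph{nested} if the join of two or more pairwise incomparable members of $\sigma$ is never connected.

The Orlik--Solomon algebra $\OS(\sM)$ is the exterior algebra on generators $\omega_i$ ($i\in E$), modulo the elements $\partial\omega_C$ for the circuits $C$. Here $\omega_C$ is the product of the $\omega_i$ over $i\in C$, and $\partial$ is the odd derivation with $\partial\omega_i=1$. Products over dependent sets vanish. The reduced algebra $\rOS(\sM)$ is the subalgebra generated by the differences $\omega_i-\omega_j$. For any $j$, it maps isomorphically onto $\OS(\sM)/(\omega_j)$. See \cite{OT} for these facts.

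Set $V=\OS^r(\sM)$. For $u\in\bc^E$ and $F\subset E$, write $u(F)=\sum_{i\in F}u_i$. The contravariant form is the map
\[
S_u:V^*\to V,\qquad
S_u(\varphi)=\sum_{B}\Bigl(\prod_{i\in B}u_i\Bigr)\varphi(\omega_B)\,\omega_B ,
\]
where $B$ runs over the bases of $\sM$.

Let $I$ be a finite set whose elements are declared even or odd. Given $A$, choose a vector space $\fh$ with linearly independent $h_i\in\fh$ and $\alpha_i\in\fh^*$ such that $\alpha_j(h_i)=a_{ij}$. Consider the Lie superalgebra generated by the abelian even subalgebra $\fh$ and by elements $e_i,f_i$ of the parity of $i$, subject to
\[
[h,e_i]=\alpha_i(h)e_i,\qquad [h,f_i]=-\alpha_i(h)f_i,\qquad [e_i,f_j]=\delta_{ij}h_i .
\]
Its quotient by the largest ideal meeting $\fh$ trivially is $\fg(A)$. For $\lambda\in\fh^*$ we put $\lambda_i=\lambda(h_i)$. We identify $Q^+=\sum\bz_+\alpha_i$ with $\bz_+^I$, ordered componentwise, so that it does not depend on $A$.

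\section{Preliminary results on the Gysin model}\label{s.prelim}

In this section $\sN$ is a connected simple matroid of rank $r+1$, and $\cG$ is the set of its proper nonempty connected flats. A \emph{weight} on $\sN$ is a complex function $u$ on the ground set whose values add up to zero.

Let $K$ be the graded-commutative algebra with generators $x_F$ of degree $2$ and $y_F$ of degree $1$ ($F\in\cG$), and relations
\begin{align}
x_\tau y_\sigma&=0&&\text{if $\sigma\cup\tau$ is not nested,}\notag\\
\textstyle\sum_{F\in\cG}u(F)x_F&=0&&\text{for every weight $u$.}\label{e.linear}
\end{align}
Here $x_\tau$ and $y_\sigma$ are the products over $\tau$ and $\sigma$, the latter in some fixed order. Thus
\[
K=\bigoplus_{\sigma\subset\cG\text{ nested}}\CH(\sigma)\,y_\sigma ,
\]
where $\CH(\sigma)$ is the Chow ring of the star of $\sigma$ in the nested set fan of $\sN$. The summand $\CH^k(\sigma)y_\sigma$ has \emph{Chow degree} $k$ and degree $2k+|\sigma|$. The algebra $K$ is defined over $\mathbb R$, and a bar denotes complex conjugation.

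Define operators of degree $1$ by
\[
R_F=\text{left multiplication by }y_F,\qquad G_F=x_F\,\partial/\partial y_F .
\]
They preserve the relations, and
\begin{equation}\label{e.clifford}
\{R_F,R_{F'}\}=\{G_F,G_{F'}\}=0,\qquad \{G_F,R_{F'}\}=\delta_{F,F'}\,x_F .
\end{equation}

The next theorem is due to Bibby, Denham and Feichtner \cite{BDF}; see also \cite{AP2}. For complex arrangements, $K$ is Morgan's model for the minimal wonderful compactification \cite{DP}.

\begin{theorem}\label{t.model}
There is an algebra homomorphism $\rOS(\sN)\to K$ which sends $\sum u_i\omega_i$ to $\sum_Fu(F)y_F$ for every weight $u$. It is a quasi-isomorphism from $(\rOS(\sN),0)$ to $(K,\sum_FG_F)$.
\end{theorem}

The nested set fan has the same support as the Bergman fan \cite{FS}. So the following theorem results from \cite{AHK} and \cite[Theorem 1.6]{ADH}; see also \cite{PP}.

\begin{theorem}\label{t.hodge}
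There is a real linear combination $\ell$ of the $x_F$ with the following properties. Let $\sigma$ be nested and let $m=r-|\sigma|$.
\begin{enumerate}
\item[(a)] $\CH^k(\sigma)=0$ for $k>m$. There is an isomorphism $\deg_\sigma:\CH^m(\sigma)\to\bc$ taking the value $1$ on $x_\tau$ whenever $\sigma\sqcup\tau$ is a maximal nested subset of $\cG$. The pairing $\deg_\sigma(ab)$ is perfect.
\item[(b)] For $2k\le m$, the map $\ell^{m-2k}:\CH^k(\sigma)\to\CH^{m-k}(\sigma)$ is bijective. The Hermitian form $(-1)^k\deg_\sigma(\ell^{m-2k}a\bar b)$ is positive definite on the kernel of $\ell^{m-2k+1}$ in $\CH^k(\sigma)$.
\end{enumerate}
\end{theorem}

Define a symmetric bilinear form on $K$ by $(ay_\sigma,by_\sigma)=\deg_\sigma(ab)$, distinct summands being orthogonal. It pairs $K^j$ perfectly with $K^{2r-j}$. By (a), we have $\deg_\sigma(x_Fa)=\deg_{\sigma\cup\{F\}}(a)$ whenever $F\notin\sigma$ and $\sigma\cup\{F\}$ is nested. Hence
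\begin{equation}\label{e.transpose}
(R_F\xi,\xi')=(\xi,G_F\xi').
\end{equation}

For a weight $u$, set
\[
d_u=\sum_F\bigl(G_F+u(F)R_F\bigr),\qquad d_u^{\,t}=\sum_F\bigl(u(F)G_F+R_F\bigr).
\]
By \eqref{e.linear}--\eqref{e.transpose}, these are mutually transposed differentials. Let $\Phi_u$ be the algebra endomorphism of $K$ with $x_F\mapsto x_F$ and $y_F\mapsto u(F)y_F$. Since
\begin{equation}\label{e.phi}
\Phi_uR_F=u(F)R_F\Phi_u\qquad\text{and}\qquad u(F)\Phi_uG_F=G_F\Phi_u,
\end{equation}
it is a chain map from $(K,d_u^{\,t})$ to $(K,d_u)$. We set
\[
W_u=\im\bigl(\Phi_u:H^r(K,d_u^{\,t})\to H^r(K,d_u)\bigr).
\]

\begin{lemma}\label{l.twisted}
Give $\rOS(\sN)$ the differential of left multiplication by $\sum u_i\omega_i$. Then $\rOS(\sN)\to(K,d_u)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Give $x_F$, $y_F$ and $\omega_i$ an auxiliary degree $1$. The homomorphism and $\sum G_F$ preserve this degree, while multiplication by $\sum u_i\omega_i$, or by its image, raises it. Both complexes therefore have finite filtrations for which the associated graded map is that of Theorem \ref{t.model}.
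\end{proof}

\section{The contravariant form as a map on cohomology}\label{s.form}

Let $\sM$ be a simple matroid of rank $r$ on $E$. From now on, $\sN$ is the matroid on $E\sqcup\{\infty_1,\infty_2\}$ obtained by adding two coloops to $\sM$ and truncating to rank $r+1$. Its circuits are the circuits of $\sM$ and the sets $B\cup\{\infty_1,\infty_2\}$, where $B$ is a basis of $\sM$. Circuits of the second kind span $\sN$. It follows that $\sN$ is simple and connected, and that
\[
\cG=\cC(\sM)\sqcup\bigl\{\{\infty_1\},\{\infty_2\}\bigr\}.
\]
A subset of $\cC(\sM)$ is nested for $\sM$ if and only if it is nested for $\sN$. Automorphisms of $\sM$ act on $\sN$ and on $K$.

Call a weight $u$ on $\sN$ \emph{admissible} if $u_{\infty_1}u_{\infty_2}\ne0$. Every element of $\bc^E$ extends to an admissible weight. We write $S_u$ for the contravariant form of the restriction of $u$ to $E$.

For $j=1,2$, the substitution $\omega_i\mapsto\omega_i-\omega_{\infty_j}$ defines a homomorphism $\OS(\sM)\to\rOS(\sN)$. Composing with the map of Theorem \ref{t.model} gives
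\[
\iota_j:\OS(\sM)\to K,\qquad
\iota_j(\omega_i)=\sum_{F\in\cC(\sM),\,F\ni i}y_F\;-\;y_{\{\infty_j\}} .
\]

\begin{lemma}\label{l.constant}
Let $u$ be admissible. Then $H^k(K,d_u)=0$ for $k\ne r$, and each $\iota_j$ induces an isomorphism $V\to H^r(K,d_u)$.
\end{lemma}

\begin{proof}
By symmetry we may take $j=2$, and by Lemma \ref{l.twisted} we may work in $\rOS(\sN)\cong\OS(\sN)/(\omega_{\infty_2})$. In this quotient, the circuits of the second kind give the relations $\omega_B\omega_{\infty_1}=0$. So the quotient is $\OS(\sM)\otimes\bigwedge[\omega_{\infty_1}]$ with its component of degree $r+1$ set to zero. As $u_{\infty_1}\neq0$, we may replace the generator $\omega_{\infty_1}$ by $\eta=\sum u_i\omega_i$. The quotient becomes $\OS(\sM)\oplus\eta\OS^{<r}(\sM)$, and the cohomology of multiplication by $\eta$ is $\OS^r(\sM)$.
\end{proof}

Let $\sigma=\{F_1,\dots,F_r\}\subset\cC(\sM)$ be nested, with $y_\sigma=y_{F_1}\cdots y_{F_r}$. Let $\res_\sigma(z)$ be the coefficient of $y_\sigma$ in $\iota_j(z)$. This defines an element $\res_\sigma\in V^*$, which does not depend on $j$. Explicitly,
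\begin{equation}\label{e.res}
\res_\sigma(\omega_{i_1}\cdots\omega_{i_r})=\det\bigl(\mathbf 1_{F_l}(i_k)\bigr)_{k,l}.
\end{equation}
Put $u_\sigma=\prod_{F\in\sigma}u(F)$. The following inversion formula is known (cf.\ \cite{SV,Lam}); we include a proof.

\begin{lemma}\label{l.inverse}
If $u(F)\ne0$ for all $F\in\cC(\sM)$, then, for every $z\in V$,
\[
\sum_\sigma\frac{\res_\sigma(z)}{u_\sigma}\,S_u(\res_\sigma)=z,
\]
where $\sigma$ runs over the nested subsets of $\cC(\sM)$ with $r$ elements.
\end{lemma}

\begin{proof}
Set $\eta_F=\sum_{i\in F}u_i\omega_i$. By \eqref{e.res}, we have $S_u(\res_\sigma)=\eta_{F_1}\cdots\eta_{F_r}$.

Let $Y(\sM)$ be the exterior algebra on the $y_F$, $F\in\cC(\sM)$, modulo the non-nested monomials, and let $Y_i=\sum_{F\ni i}y_F$. Define a linear map $\psi:Y(\sM)\to\OS(\sM)$ by sending a nested monomial $\prod y_F$ to $\prod\eta_F/u(F)$. We must show that
\begin{equation}\label{e.psi}
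\psi(Y_{i_1}\cdots Y_{i_r})=\omega_{i_1}\cdots\omega_{i_r}
\end{equation}
for every basis $B=\{i_1,\dots,i_r\}$. We use induction on $|E|$, the empty matroid being trivial. If $\sM$ is disconnected, then $Y(\sM)$, $\OS(\sM)$ and $\psi$ are tensor products over the components, and \eqref{e.psi} follows by induction.

Suppose that $\sM$ is connected, and write $Y_i=y_E+Y'_i$. A nested set not containing $E$ has a proper flat as its join. Hence $Y'_{i_1}\cdots Y'_{i_r}=0$. For the same reason, $\prod_{l\ne k}Y'_{i_l}$ involves only flats contained in the hyperplane $H_k$ spanned by $B\setminus\{i_k\}$. So it equals the corresponding product in $Y(\sM|H_k)$. We have
\[
Y_{i_1}\cdots Y_{i_r}=y_E\sum_k(-1)^{k-1}\prod_{l\neq k}Y'_{i_l}.
\]
By induction, the left side of \eqref{e.psi} is therefore $\eta_E\,\partial\omega_B/u(E)$. This equals $\omega_B$, because $0=\partial(\eta_E\omega_B)=u(E)\omega_B-\eta_E\,\partial\omega_B$.
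\end{proof}

\begin{proposition}\label{p.form}
For every admissible weight $u$, the map $\iota_2$ induces an isomorphism $\im S_u\cong W_u$.
\end{proposition}

\begin{proof}
By Lemma \ref{l.constant} and duality, we have isomorphisms
\[
\iota_2:V\to H^r(K,d_u),\qquad
\iota_1^{\,t}:H^r(K,d_u^{\,t})\to V^*,\quad \iota_1^{\,t}[\xi]=(\xi,\iota_1(\,\cdot\,)).
\]
Let $T_u=\iota_2^{-1}\circ\Phi_u\circ(\iota_1^{\,t})^{-1}:V^*\to V$. We claim that $T_u=S_u$.

The dimensions of all the cohomology groups are constant on the set of admissible weights. Hence the cocycles and the coboundaries form vector bundles over this set, and $T_u$ is continuous in $u$. It is thus enough to prove the claim when $u(F)\ne0$ for all $F\in\cG$. In that case $\Phi_u$ is invertible, and
\[
T_u^{-1}(z)(z')=\bigl(\Phi_u^{-1}\iota_2(z),\iota_1(z')\bigr)\qquad(z,z'\in V).
\]
Both $\iota_2(z)$ and $\iota_1(z')$ are linear combinations of monomials $y_\sigma$ with $|\sigma|=r$. The first does not involve $y_{\{\infty_1\}}$, and the second does not involve $y_{\{\infty_2\}}$. So only the sets $\sigma\subset\cC(\sM)$ contribute to the pairing, and
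\[
T_u^{-1}(z)=\sum_\sigma\frac{\res_\sigma(z)}{u_\sigma}\,\res_\sigma .
\]
By Lemma \ref{l.inverse}, $S_uT_u^{-1}$ is the identity. This proves the claim, and with it the proposition.
\end{proof}

\section{K\"ahler identities for the Gysin model}\label{s.kahler}

Let $\mathsf h$ act on $K^j$ as the scalar $j-r$, so that it acts on $\CH^k(\sigma)y_\sigma$ as $2k-m$, where $m=r-|\sigma|$. By Theorem \ref{t.hodge}(b), there is an operator $\Lambda$ such that $(\ell,\mathsf h,\Lambda)$ is an $\mathfrak{sl}_2$-triple with $[\ell,\Lambda]=\mathsf h$. It preserves each $\CH(\sigma)y_\sigma$ and lowers the Chow degree by one.

Let $\xi\in\CH^k(\sigma)y_\sigma$ be primitive, and let $n=m-2k$. For $0\le j\le n$, set $\xi_j=\ell^j\xi/j!$. Define a real operator $\star$ on $K$ by $\star\,\xi_j=(-1)^k\xi_{n-j}$. By Theorem \ref{t.hodge}(b) and the Lefschetz decomposition,
\[
\langle\xi,\xi'\rangle=(\xi,\star\,\overline{\xi'})
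\]
is a positive definite Hermitian form on $K$. We write $X^*$ for the adjoint of an operator $X$.

\begin{lemma}\label{l.kahler}
For every $F\in\cG$, we have $R_F^*=[\Lambda,G_F]$ and $G_F^*=-[\Lambda,R_F]$.
\end{lemma}

\begin{proof}
The Weyl element $w=e^{\ell}e^{-\Lambda}e^{\ell}$ satisfies $w\xi_j=(-1)^j\xi_{n-j}$. Hence $\star=w\kappa$, where $\kappa$ acts as $(-1)^i$ in Chow degree $i$.

Let $X$ be $R_F$ or $G_F$. Then $[\ell,X]=0$ and $[\mathsf h,X]=X$, so $X$ is a highest weight vector of weight $1$ for the adjoint action of $\mathfrak{sl}_2$ on $\operatorname{End}K$. Consequently $w^{-1}Xw=[\Lambda,X]$. By \eqref{e.transpose},
\[
R_F^*=\star^{-1}G_F\,\star=\kappa[\Lambda,G_F]\kappa,\qquad
G_F^*=\star^{-1}R_F\,\star=\kappa[\Lambda,R_F]\kappa .
\]
Finally, $[\Lambda,G_F]$ preserves the Chow degree, and $[\Lambda,R_F]$ lowers it by one.
\end{proof}

Fix a subset $Z\subset\cG$. For families of complex numbers $s=(s_F)$ and $t=(t_F)$ indexed by $\cG\setminus Z$, set
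\[
D(s,t)=\sum_{F\notin Z}(s_FG_F+t_FR_F).
\]

\begin{proposition}\label{p.laplace}
Suppose that, in $K$,
\begin{equation}\label{e.moment}
\sum_{F\notin Z}s_Ft_F\,x_F=0\qquad\text{and}\qquad\sum_{F\notin Z}\bigl(|t_F|^2-|s_F|^2\bigr)x_F=0 .
\end{equation}
Let $D=D(s,t)$ and $D'=D(\bar t,-\bar s)$. Then
\[
D^2=D'^2=\{D,D'\}=\{D',D^*\}=0\qquad\text{and}\qquad\{D,D^*\}=\{D',D'^*\}.
\]
\end{proposition}

\begin{proof}
By \eqref{e.clifford}, $D^2$ and $\{D,D'\}$ are multiplication by the first and the second sum in \eqref{e.moment}, and $D'^2$ is multiplication by minus the conjugate of the first. So these three operators vanish. Lemma \ref{l.kahler} gives
\[
D^*=[\Lambda,D'],\qquad D'^*=-[\Lambda,D].
\]
Hence $\{D',D^*\}=[\Lambda,D'^2]=0$, and
\[
\{D,D^*\}-\{D',D'^*\}=[\Lambda,\{D,D'\}]=0.\qedhere
\]
\end{proof}

\section{Constancy of the rank}\label{s.rank}

We keep the subset $Z$, and set
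\[
\delta_!=\sum_{F\in Z}R_F,\qquad\delta_*=\sum_{F\in Z}G_F .
\]
Define the \emph{$Z$-degree} of $\CH(\sigma)y_\sigma$ to be $|\sigma\cap Z|$, and let $\Pi$ be the projection onto $Z$-degree zero. The operators $D(s,t)$ and $\Lambda$ preserve the $Z$-degree, while $\delta_!$ raises it by one and $\delta_*$ lowers it by one. By \eqref{e.clifford}, both $\delta_!$ and $\delta_*$ have square zero and anticommute with every $D(s,t)$. Moreover, $\Pi\delta_!=0=\delta_*\Pi$. So whenever $D(s,t)^2=0$ we may define
\[
W(s,t)=\im\bigl(\Pi:H^r(K,D(s,t)+\delta_!)\to H^r(K,D(s,t)+\delta_*)\bigr).
\]

Call $\{F\in\cG:u(F)=0\}$ the \emph{zero set} of a weight $u$.

\begin{lemma}\label{l.gauge}
Let $u$ be a weight with zero set $Z$. If $s_Ft_F=u(F)$ for all $F\notin Z$, then $W(s,t)\cong W_u$.
\end{lemma}

\begin{proof}
For nonzero numbers $c_F$ ($F\notin Z$), let $\theta_c$ be the automorphism of $K$ which multiplies $y_F$ by $c_F$ and fixes the other generators. It commutes with $\Pi$, $\delta_!$ and $\delta_*$. As in \eqref{e.phi},
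\[
\theta_c\,D(s,t)\,\theta_c^{-1}=D(s/c,\,tc).
\]
Taking $c=s$ gives $W(s,t)\cong W(1,u)$. Next, we have $d_u=D(1,u)+\delta_*$ and $d_u^{\,t}=D(u,1)+\delta_!$. For $c_F=u(F)$, the map $\theta_c$ carries $d_u^{\,t}$ to $D(1,u)+\delta_!$, and $\Phi_u=\Pi\theta_c$. Hence $W_u=W(1,u)$.
\end{proof}

\begin{proposition}\label{p.twistor}
If $s$ and $t$ satisfy \eqref{e.moment}, then, for every $\zeta\in\bc$,
\[
W(s+\zeta\bar t,\;t-\zeta\bar s)\cong W(s,t).
\]
\end{proposition}

\begin{proof}
Let $D$ and $D'$ be as in Proposition \ref{p.laplace}. Then $D(s+\zeta\bar t,t-\zeta\bar s)=D+\zeta D'$, which has square zero. Let $K'=\ker D'$. This subspace is graded by the degree and by the $Z$-degree. It is stable under $D$, $D^*$, $\delta_!$ and $\delta_*$, since each of them anticommutes with $D'$.

Let $\delta$ be $\delta_!$ or $\delta_*$. We claim that $K/K'$ is acyclic for the differential $D+\zeta D'+\delta$. The operator $\Delta=\{D,D^*\}=\{D',D'^*\}$ is self-adjoint, and its kernel lies in $K'$. So it is invertible on $K/K'$. It also preserves the $Z$-degree. By Proposition \ref{p.laplace},
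\[
\{D+\zeta D'+\delta,\;D^*\}=\Delta+\{\delta,D^*\}.
\]
The last term shifts the $Z$-degree by one in a fixed direction. So the right side is invertible on $K/K'$, while the left side is a null-homotopic chain map. This proves the claim.

The inclusion of $K'$ in $K$ is therefore a quasi-isomorphism for both choices of $\delta$, and it commutes with $\Pi$. Since $D'$ vanishes on $K'$, we obtain
\[
W(s+\zeta\bar t,t-\zeta\bar s)\cong\im\bigl(\Pi:H^r(K',D+\delta_!)\to H^r(K',D+\delta_*)\bigr).
\]
The right side does not depend on $\zeta$.
\end{proof}

\begin{corollary}\label{c.line}
Let $u$ be a weight with zero set $Z$, let $v$ be a real weight with $v(F)=0$ for all $F\in Z$, and let $\zeta\in\bc$. If the weight $u_\zeta=u+\zeta v-\zeta^2\bar u$ also has zero set $Z$, then $W_{u_\zeta}\cong W_u$.
\end{corollary}

\begin{proof}
For $F\notin Z$, there is a unique $s_F>0$ with $|u(F)|^2s_F^{-2}-s_F^2=v(F)$. Put $t_F=u(F)/s_F$. Then \eqref{e.moment} holds, by \eqref{e.linear} applied to $u$ and to $v$. Further,
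\[
(s_F+\zeta\bar t_F)(t_F-\zeta\bar s_F)=u(F)+\zeta v(F)-\zeta^2\overline{u(F)} .
\]
Now combine Lemma \ref{l.gauge} and Proposition \ref{p.twistor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.matroid}]
Extend $u$ and $u'$ to admissible weights on $\sN$. They are $\Gamma$-invariant, and they have the same zero set $Z\subset\cC(\sM)$. Every weight with this zero set is admissible. By Proposition \ref{p.form}, it suffices to show that $W_u\cong W_{u'}$. That proposition also shows that $W_{cu}\cong W_u$ for $c\in\bc^*$, because $S_{cu}=c^rS_u$.

For all but finitely many angles $\vartheta$, the real weight $u_0=\operatorname{Re}(e^{-i\vartheta}u)$ has zero set $Z$. Apply Corollary \ref{c.line} with $v=0$ and $\zeta=ie^{i\vartheta}$. Then $u_\zeta=2e^{i\vartheta}u_0$, so $W_u\cong W_{u_0}$. In the same way, $W_{u'}\cong W_{u_0'}$ for a real weight $u_0'$ with zero set $Z$.

Now apply Corollary \ref{c.line} to $u_0$, with $v=u_0'$ and $\zeta=1$. The resulting weight is $u_0+u_0'-u_0=u_0'$. Hence $W_{u_0}\cong W_{u_0'}$.

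All the weights used are $\Gamma$-invariant, and so are the families $s$ and $t$ constructed from them. The isomorphisms above are induced by $\iota_2$, by the maps $\theta_c$, and by the inclusions $K'\subset K$. All of these commute with $\Gamma$. (The class $\ell$ was used only to prove that the inclusions are quasi-isomorphisms, so it need not be invariant.)
\end{proof}

\begin{remark}\label{r.signs}
Let $u$ be real and admissible. Take $v=0$ in the proof of Corollary \ref{c.line}, apply Proposition \ref{p.twistor} with $\zeta=1$, and rescale the $y_F$. This shows that $\im S_u$ is isomorphic to the image of the map $H^r(K,d_!)\to H^r(K,d_*)$ induced by $\Pi$, where
\[
d_!=\sum_{u(F)>0}G_F+\sum_{u(F)\le0}R_F,\qquad
d_*=\sum_{u(F)\ge0}G_F+\sum_{u(F)<0}R_F .
\]
In this description the weights enter only through their signs.
\end{remark}

\section{Characters of irreducible highest weight modules}\label{s.characters}

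Fix $0\ne\beta\in Q^+$, and choose a map $c:\{1,\dots,k\}\to I$ with $\sum_j\alpha_{c(j)}=\beta$. Call $j$ odd if $c(j)$ is odd. Let $\Gamma\subset\mathfrak S_k$ be the group of permutations preserving $c$. Let $\chi_1(g)$ be the sign of the restriction of $g\in\Gamma$ to the odd indices, and let $\chi=\chi_1\cdot\sgn$.

Let $\sM$ be the cycle matroid of the complete graph on $\{0,1,\dots,k\}$. It has rank $k$, and $\dim V=k!$. Give its edges the $\Gamma$-invariant weights
\[
u_{\{0,j\}}=\lambda_{c(j)},\qquad u_{\{i,j\}}=-a_{c(i)c(j)}\quad(1\le i<j\le k).
\]

For Lie algebras, the next proposition is contained in \cite{SV}. We give a direct proof which keeps track of the parities.

\begin{proposition}\label{p.shapovalov}
The dimension of $L(\lambda)_{\lambda-\beta}$ is the multiplicity of $\chi$ in $\im S_u$.
\end{proposition}

\begin{proof}
View $\pi\in\mathfrak S_k$ as the ordering $\pi(1),\dots,\pi(k)$ of the indices, with the vertex $0$ placed first. For $\pi,\pi'\in\mathfrak S_k$, set
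\[
P(\pi',\pi)=\prod_{j=1}^k\Bigl(\lambda_{c(j)}-\sum_i a_{c(i)c(j)}\Bigr),
\]
where the sum is over the indices $i\ge1$ which precede $j$ in both $\pi$ and $\pi'$.

We first compute $S_u$. Let $F_l$ be the edge set of the complete graph on $\{0,\pi(1),\dots,\pi(l)\}$. Let $\varphi_\pi$ be $\sgn(\pi)$ times the residue along the chain $F_1\subset\dots\subset F_k$. For a spanning tree $T$ rooted at $0$, let $\omega_T$ be the product, over $j=1,\dots,k$ in this order, of the generators for the edges joining $j$ to its parent. By \eqref{e.res}, $\varphi_\pi(\omega_T)=1$ if every vertex comes after its parent in $\pi$, and $\varphi_\pi(\omega_T)=0$ otherwise. Evaluating on paths which start at $0$ shows that the $\varphi_\pi$ form a basis of $V^*$. Summing over trees gives
\begin{equation}\label{e.P}
\varphi_\pi\bigl(S_u\varphi_{\pi'}\bigr)=P(\pi',\pi).
\end{equation}
The group $\Gamma$ acts by $g\varphi_\pi=\sgn(g)\varphi_{g\pi}$.

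Now let $v_\lambda$ be a highest weight vector of $L(\lambda)$, and define $b(\pi',\pi)\in\bc$ by
\[
e_{c(\pi'(1))}\cdots e_{c(\pi'(k))}\,f_{c(\pi(k))}\cdots f_{c(\pi(1))}\,v_\lambda=b(\pi',\pi)\,v_\lambda .
\]
The vectors $f_{c(\pi(k))}\cdots f_{c(\pi(1))}v_\lambda$ span $L(\lambda)_{\lambda-\beta}$. By irreducibility, a vector of this weight is zero if it is killed by all the monomials in the $e_i$ of weight $\beta$. So $\dim L(\lambda)_{\lambda-\beta}$ is the rank of the matrix $b$.

To compute $b$, move the $e_i$ to the right one at a time. Each of them removes one factor $f_i$ with the same index. The terms thus correspond to the possible orders of removal, which are the reverses of the orderings $g\pi'$ with $g\in\Gamma$. In the term for $g\pi'$, the removal of $j$ contributes the $j$-th factor of $P(g\pi',\pi)$. There is also a sign for each pair of odd indices ordered differently by $g\pi'$ and by $\pi$. Let $\varepsilon(\pi)$ be the sign of the ordering induced by $\pi$ on the odd indices. Since $\varepsilon(g\pi')=\chi_1(g)\varepsilon(\pi')$, we get
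\begin{equation}\label{e.b}
b(\pi',\pi)=\varepsilon(\pi')\varepsilon(\pi)\sum_{g\in\Gamma}\chi_1(g)P(g\pi',\pi).
\end{equation}
By \eqref{e.P}, the sum equals $\varphi_\pi\bigl(S_u\sum_g\chi(g)\,g\varphi_{\pi'}\bigr)$. So the rank of $b$ is the rank of $S_u$ on the $\chi$-isotypic component of $V^*$. Since $S_u$ commutes with $\Gamma$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The case $\beta=0$ is trivial, so let $\beta\neq0$. The connected flats of $\sM$ are the edge sets $F_J$ of the complete subgraphs on subsets $J\subset\{0,\dots,k\}$ with $|J|\ge2$. Let $\gamma=\sum_{j\in J\setminus\{0\}}\alpha_{c(j)}$, so that $0<\gamma\le\beta$. Then
\[
u(F_J)=\begin{cases}-q(\gamma)&\text{if }0\notin J,\\ -q_\lambda(\gamma)&\text{if }0\in J.\end{cases}
\]
So the weights attached to $(A,\lambda)$ and to $(A',\lambda')$ satisfy the hypothesis of Theorem \ref{t.matroid}. The result follows from Proposition \ref{p.shapovalov}.
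\end{proof}

\begin{corollary}\label{c.loci}
For any $\beta\in Q^+$ and $n\ge0$, the set of parameters $(a_{ij},\lambda_i)$ for which $\dim L(\lambda)_{\lambda-\beta}\le n$ is a finite union of rational linear subspaces. Each of them is an intersection of some of the hyperplanes $q(\gamma)=0$ and $q_\lambda(\gamma)=0$, with $0<\gamma\le\beta$.
\end{corollary}

\begin{proof}
The set is closed, being defined by the vanishing of minors of $b$. By Theorem \ref{t.main}, it is a union of strata of the arrangement formed by these hyperplanes. It is therefore the union of the closures of these strata.
\end{proof}

Let $M(\lambda)$ be the Verma module of $\fg(A)$. The multiplicities $[M(\lambda):L(\lambda-\gamma)]$ are defined by the expansion of $\ch M(\lambda)$ in irreducible characters. The Casimir operator shows that they vanish unless $q_\lambda(\gamma)=0$ (cf.\ \cite{KK,GK07}).

\begin{corollary}\label{c.mult}
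Fix $I$, the parities, and $0\neq\beta\in Q^+$.
\begin{enumerate}
\item[(a)] The root multiplicity $\dim\fg(A)_\beta$ depends only on the set of $0<\gamma\le\beta$ with $q(\gamma)=0$.
\item[(b)] Under the hypothesis of Theorem \ref{t.main},
\[
[M(\lambda):L(\lambda-\beta)]=[M(\lambda'):L(\lambda'-\beta)].
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $A$ and $A'$ give the same set. Choose $\lambda$ and $\lambda'$ so that $q_\lambda$ and $q'_{\lambda'}$ have no zero with $0<\gamma\le\beta$. Then the Verma modules agree with their irreducible quotients in the weights $\lambda-\gamma$ and $\lambda'-\gamma$, for all $\gamma\le\beta$. By Theorem \ref{t.main}, the two Verma modules have the same multiplicities in this range. The Poincar\'e--Birkhoff--Witt theorem recovers the root multiplicities from them, by induction on $\gamma$.

(b) By (a), the multiplicities of the weights $\lambda-\gamma$ in $M(\lambda)$ and $\lambda'-\gamma$ in $M(\lambda')$ agree for $\gamma\le\beta$. We have
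\[
q_{\lambda-\gamma}(\gamma')=q_\lambda(\gamma+\gamma')-q_\lambda(\gamma).
\]
So if $q_\lambda(\gamma)=0$, Theorem \ref{t.main} applies to $(A,\lambda-\gamma)$ and $(A',\lambda'-\gamma)$, with $\beta-\gamma$ in place of $\beta$. The two composition multiplicities are thus determined by the same unitriangular system of equations.
\end{proof}

If all $a_{ij}$ and $\lambda_i$ are real, then \eqref{e.b} shows that $b$ is a real symmetric matrix. It is the Gram matrix, on a spanning set of $L(\lambda)_{\lambda-\beta}$, of the Hermitian Shapovalov form, for which $e_i$ is adjoint to $f_i$.

\begin{corollary}\label{c.signature}
For real parameters, the signature of the Shapovalov form on $L(\lambda)_{\lambda-\beta}$ depends only on the signs, in $\{+,0,-\}$, of $q(\gamma)$ and $q_\lambda(\gamma)$ for $0<\gamma\le\beta$. In particular, whether this form is positive definite on $L(\lambda)$ depends only on the signs of $q$ and $q_\lambda$ on $Q^+$.
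\end{corollary}

\begin{proof}
The parameters with prescribed signs form a convex set, on which $b$ has constant rank by Theorem \ref{t.main}. A continuous family of real symmetric matrices of constant rank over a connected set has constant signature.
\end{proof}

\end{document}
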